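# Mean-field critical slowing down for the Ising model above four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dynamical critical exponent of Glauber dynamics for the nearest-neighbour Ising model in every dimension $d\ge5$. The spectral gap on $\mathbb Z^d$ has order $\beta_c-\beta$. At $\beta_c$, a free box of side $L$ has relaxation time of order $L^2$, and the infinite-volume magnetization decays like $t^{-1/2}$. On the torus with $n$ sites, the mixing time has order $\sqrt n$, that is, $n^{3/2}$ single-site updates, throughout the window $|\beta-\beta_c|=O(n^{-1/2})$. This is the law that Ding, Lubetzky and Peres found on the complete graph. None of these bounds has a logarithmic loss. We also determine the critical mixing exponent on random regular graphs.

## 1. Introduction

Let $V$ be finite. Let $J$ be a symmetric matrix with nonnegative entries, zero diagonal and row sums at most 1. The Ising measure is
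$$\mu_{\beta,h}(\sigma)\propto\exp\Big(\tfrac\beta2\langle\sigma,J\sigma\rangle+\langle h,\sigma\rangle\Big),\qquad \sigma\in\{\pm1\}^V,\quad h\in\mathbb R^V .$$
On subsets of $\mathbb Z^d$ and on tori, $J_{xy}=1/(2d)$ for neighbours. On a $\Delta$-regular graph, $J_{xy}=1/\Delta$ for neighbours. A boundary condition is a particular choice of $h$.

We run heat-bath Glauber dynamics with each site updated at rate one, so times should be multiplied by $|V|$ to count updates. Write $t_{\rm rel}$ for the inverse spectral gap and $t_{\rm mix}$ for the total-variation mixing time. Let $C_{\rm LS}$ be the least constant such that, for all $f>0$,
$$\operatorname{Ent}_\mu f\le C_{\rm LS}\,\mathcal E_\mu(\sqrt f),\qquad \mathcal E_\mu(u)=\sum_x\mu\big[(u(\sigma^x)-u(\sigma))^2\big],$$
where $\sigma^x$ is $\sigma$ flipped at $x$.

For bounded $\beta$ and $\|h\|_\infty$, the form $\mathcal E_\mu$ is comparable to the Dirichlet form of the dynamics. With $S=\sum_x\sigma_x$ and $f_t$ the density at time $t$, the following bounds are then standard:
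$$c\,\frac{\operatorname{Var}_\mu S}{|V|}\le t_{\rm rel}\le KC_{\rm LS},\qquad \frac{d}{dt}\operatorname{Ent}_\mu f_t\le-c\,\mathcal E_\mu(\sqrt{f_t}),\qquad t_{\rm mix}\le KC_{\rm LS}\log(2|V|).\tag{1.1}$$

### Previous work

Ding, Lubetzky and Peres [DLP], extending [LLP], analysed the complete graph on $n$ vertices, where $\beta_c=1$. For $\beta=1-\delta$ with $\delta^2n\to\infty$, they proved $t_{\rm rel}\sim1/\delta$ and cutoff at time $\frac1{2\delta}\log(\delta^2n)$. For $|\beta-1|=O(n^{-1/2})$, they proved $t_{\rm rel}\asymp t_{\rm mix}\asymp\sqrt n$. Their stated motivation was that this model approximates high-dimensional tori.

For $d>4$, physics predicts $t_{\rm rel}\asymp(\beta_c-\beta)^{-1}$ and the dynamical exponent $z=2$ [HH]. The best rigorous results known to me are the following.

* For $d\ge5$, Bauerschmidt and Dagallier [BD] proved that $C_{\rm LS}$ is at most a power of $(\beta_c-\beta)^{-1}$, and at most a power of $L$ at $\beta_c$. Their power depends on the amplitude of the susceptibility, and they note that it is not the expected one.
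* Lubetzky and Sly [LS] proved polynomial mixing at $\beta_c$ for $d=2$. Hu [Hu] obtained polynomial decay of critical autocorrelations from finite-volume bounds.
* The lower bound $z\ge2$ is in [MSW]. Sharp exponents were known for hierarchical models [BB1].
* At the uniqueness threshold on graphs of maximum degree $\Delta$, mixing is polynomial [CCYZ], and Pei [P] gives $t_{\rm mix}=O(n^{1+2/(\Delta-2)}\log n)$. On random regular graphs, Prodromidis and Sly [PS] proved $t_{\rm mix}\ge c\sqrt n$.

### Results

The field is zero unless stated otherwise.

**Theorem 1.** *Let $d\ge5$. The following hold with constants depending only on $d$.*

*(a) For $\beta<\beta_c$, every finite $V\subset\mathbb Z^d$ and every $h\in\mathbb R^V$, we have $C_{\rm LS}\le K/(\beta_c-\beta)$. In infinite volume,*
$$t_{\rm rel}\asymp C_{\rm LS}\asymp(\beta_c-\beta)^{-1}.$$

*(b) At $\beta_c$, in a box of side $L$, we have $C_{\rm LS}\le KL^2$ for every field and boundary condition. With free boundary condition, $t_{\rm rel}\asymp C_{\rm LS}\asymp L^2$.*

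*(c) At $\beta_c$, the dynamics on $\mathbb Z^d$ started from all plus satisfies $\mathbb E_+\sigma_0(t)\asymp t^{-1/2}$ for $t\ge1$.*

**Theorem 2.** *Fix $d\ge5$ and $\lambda\ge0$. On the torus $(\mathbb Z/L\mathbb Z)^d$ with $L$ large, put $n=L^d$. Let $0\le\beta\le\beta_c+\lambda n^{-1/2}$ and $\delta=\max(\beta_c-\beta,n^{-1/2})$. Then*
$$t_{\rm rel}\asymp C_{\rm LS}\asymp\delta^{-1},\qquad t_{\rm mix}\le K\delta^{-1}\log(1+\delta^2n).$$
*In particular, if $|\beta-\beta_c|\le\lambda n^{-1/2}$, then $t_{\rm mix}\asymp\sqrt n$ and there is no cutoff.*

**Theorem 3.** *Fix $\Delta\ge3$, and define $\beta_c$ by $(\Delta-1)\tanh(\beta_c/\Delta)=1$. On a random $\Delta$-regular graph with $n$ vertices, at $\beta_c$, we have $t_{\rm mix}=n^{1/2+o(1)}$ with high probability.*

We do not treat $d\le4$ or the supercritical side beyond the window. On the subcritical side, our mixing bound has the Curie–Weiss order, but we prove neither cutoff nor the matching logarithmic factor in the lower bound.

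All three theorems follow from one criterion. Write $m(h)$ and $C(h)$ for the mean and covariance matrix of $\sigma$ under $\mu_{\beta,h}$, and put $G=C(0)$.

**Theorem 4.** *Let $A,D\ge1$, $p\in(1,2)$, $\beta\ge0$ and $\delta>0$. Suppose $T:=\beta+\delta\le A$, and let $n\ge\max(|V|,\delta^{-2})$. For $s\in[\delta,T]$, let $G_s$ be the zero-field two-point function at inverse temperature $T-s$, and put $\chi_s=A/s$. Assume that, for all $s$ and $x$,*
$$\sum_yG_s(x,y)\le\chi_s,\tag{H1}$$
$$\sum_y\big(G_s(x,y)-\chi_s/n\big)_+^p\le A,\tag{H2}$$
$$\sum_yG_s(x,y)^{1/2}\le D\chi_s^A.\tag{H3}$$
*Then, for every $\alpha>0$ and every $h\in\mathbb R^V$,*
$$C_{\rm LS}(\mu_{\beta,h})\le K(A,p,\alpha)\,D^\alpha/\delta .$$

Condition (H1) is the mean-field susceptibility bound, with any amplitude. Condition (H2) slightly strengthens the bubble condition. On lattices, (H3) is automatic.

### Method

We use stochastic localization [E, CE], equivalently the Polchinski flow [BB2, BD]. It lowers $\beta$ while adding a random field. Bounding the covariance along the flow by its worst case $A/s$ puts $A$ into the exponent. We show instead that the Gaussian part of the field reduces the effective amplitude to 1, up to an integrable error, whatever the deterministic part is.

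This needs bounds on third and fourth cumulants in fields of arbitrary signs. We obtain them from a new zero-free region, of width $c\chi^{-3/2}$ around every real field, where $\chi$ is the susceptibility.

Several ideas come from earlier work. The recursion in Section 2 is Weitz's [W]. Lemma 5 is analogous to the almost Schwarz inclusion of one-dimensional dynamics [FM]. Third cumulants and Riccati equations appear in localization in [E, AKV], and the linearized flow appears in [KL].

### Conventions and correlation inequalities

We write $\|v\|$ for the Euclidean norm, $|v|$ for the vector of absolute values, and $\partial_v$ for the derivative in $h$ in direction $v$. In Sections 2–5, the constants $K$ depend only on $A$, $p$ and auxiliary exponents.

We use the FKG, Griffiths and GHS inequalities, and the Lebowitz inequality in the entrywise form $\partial_\beta G\le GJG$. We also use the Ding–Song–Sun inequalities [DSS, Theorem 1.1 and Corollary 1.3]: for $g\in\mathbb R^V$ and $k\in[0,\infty)^V$,
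$$m_x(g+k)-m_x(g-k)\le2m_x(k),\qquad 0\le C_{xy}(g)\le G_{xy}.\tag{1.2}$$

## 2. Analyticity around every real field

Fix $\beta\le A$, and let $\chi\ge1$ bound the row sums of $G$. Define a norm on $\mathbb C^V$ by
$$N(v)=\max_x\sum_yG_{xy}|v_y|.$$
For a compact real interval $I$, let $\mathbb D(I)$ be the closed disc with diameter $I$. Under Minkowski addition, $\mathbb D(I)+\mathbb D(I')=\mathbb D(I+I')$. For $j\ge0$ and $|\operatorname{Im}z|<\pi/2$, put
$$F_j(z)=\frac12\int_{-j}^j\tanh(z+u)\,du .$$

**Lemma 5.** *There is an absolute constant $K_0$ with the following property. If $I$ has half-length $r\le1$ and $z\in\mathbb D(I)$, then $F_j(z)$ is within distance $K_0jr^3$ of $\mathbb D(F_j(I))$.*

*Proof.* On the real line, $0\le F_j'\le j$ and $|F_j''|\le2F_j'$. Let $t$ be the centre of $I$. The quadratic Taylor polynomial of $F_j(t+w)$ is therefore
$$F_j(t)+F_j'(t)(w+\gamma w^2),\qquad \gamma\in[-1,1].$$
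Its values at $w=\pm r$ span an interval with centre $F_j(t)+F_j'(t)\gamma r^2$ and half-length $F_j'(t)r$. For $|w|=r$ we have $w^2-r^2=w(w-\bar w)$, so
$$|w+\gamma(w^2-r^2)|=r\,|1+2i\gamma\operatorname{Im}w|\le r+2r^3 .$$
By the maximum principle, the same bound holds for $|w|\le r$. Finally, $|F_j'''|\le Kj$ on $|\operatorname{Im}z|\le1$. Replacing the polynomial by $F_j$ thus moves the image point and both endpoints by $O(jr^3)$. ∎

**Proposition 6.** *There is $c_0=c_0(A)>0$ such that the following holds with $\rho=c_0\chi^{-1/2}$. For every $g\in\mathbb R^V$ and $x\in V$, the function $\zeta\mapsto m_x(g+\zeta)$ extends holomorphically to $\{N(\zeta)<\rho/2\}$. On this set,*
$$|m_x(g+\zeta)-m_x(g)|\le K\rho .$$

Since $m$ is the logarithmic gradient of the partition function, the latter has no zeros with $\|\operatorname{Im}h\|_\infty<\frac12c_0\chi^{-3/2}$.

*Proof.* For $x\in U\subset V$ and real $h$, let $\Lambda_x^U(h)=\operatorname{artanh}m_x^U(h)$, where $m^U$ refers to the model restricted to $U$. Then
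$$0\le\partial_y\Lambda^U_x\le G_{xy}.\tag{2.1}$$
Indeed, $\partial_y\Lambda_x^U=C^U_{xy}/(1-(m_x^U)^2)$ does not depend on $h_x$. Choose $h_x$ so that $m^U_x=0$, and apply (1.2) and the Griffiths inequality.

Put $U'=U\setminus\{x\}$ and $j_y=\beta J_{xy}$. Fixing $\sigma_x=\pm1$ adds the field $\pm j$ on $U'$. Change $-j$ to $j$ one coordinate at a time, and telescope the ratio of partition functions. This gives
$$\Lambda_x^U(h)=h_x+\sum_{y\in U'}F_{j_y}\big(\Lambda_y^{U'}(h+w^y)\big).\tag{2.2}$$
Here, for a fixed ordering of $U'$, the real vector $w^y$ has entries $j_z$, $0$ and $-j_z$ for $z<y$, $z=y$ and $z>y$ respectively.

Choose $c_0\le1/4$ with $K_0Ac_0^2\le1/2$. Given $\zeta$ with $N(\zeta)<\rho/2$, set
$$k=|\zeta|+K_0A\rho^3\mathbf 1 .$$
Then $N(k)\le\rho/2+K_0A\chi\rho^3\le\rho$. By (2.1), every interval
$$I_x^U(g)=[\Lambda_x^U(g-k),\Lambda_x^U(g+k)]$$
has half-length at most $\rho$. Applying (2.2) at both endpoints gives
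$$I_x^U(g)=[g_x-k_x,g_x+k_x]+\sum_{y\in U'}F_{j_y}\big(I_y^{U'}(g+w^y)\big).\tag{2.3}$$

We claim, for all real $g$, that (2.2) defines $\Lambda^U_x(g+\zeta)$ holomorphically in $\zeta$, and that
$$\Lambda_x^U(g+\zeta)\in\mathbb D(I_x^U(g)).$$
We use induction on $|U|$, the case $|U|=1$ being clear. By the induction hypothesis, the arguments of the functions $F_{j_y}$ have imaginary part at most $\rho$ in modulus. This gives holomorphy.

By Lemma 5, each summand in (2.2) lies in the disc over the corresponding interval in (2.3), up to an error of modulus at most $K_0j_y\rho^3$. The sum of $\zeta_x$ and these errors has modulus at most $k_x$. Adding the discs proves the claim.

Hence $|\Lambda^V_x(g+\zeta)-\Lambda^V_x(g)|\le2\rho\le1/2$. Applying $\tanh$ finishes the proof. ∎

Cauchy's estimates now give, for real vectors $v_1,\dots,v_k$,
$$\sup_h|\partial_{v_1}\cdots\partial_{v_k}m_x(h)|\le K_k\,\chi^{(k-1)/2}\prod_{i=1}^kN(v_i).\tag{2.4}$$
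Here and below, suprema over $h$ are over $\mathbb R^V$.

The next lemma says that an improvement of (2.4) nearly survives one more derivative.

**Lemma 7.** *Let $\theta\in(0,1)$ and $\phi\ge0$, and let $N_i\ge N(v_i)$ be positive numbers. If*
$$\sup_h|\partial_{v_1}\cdots\partial_{v_k}m_x|\le\phi\,\chi^{(k-1)/2}N_1\cdots N_k,$$
*then*
$$\sup_h|\partial_{v_1}\cdots\partial_{v_{k+1}}m_x|\le K_{k,\theta}\,\phi^\theta\chi^{k/2}N_1\cdots N_{k+1}.$$

*Proof.* By (2.4), we may assume $\phi\le1$. For fixed $h$ and $t\in\mathbb R$, put
$$F(t)=\frac{(\partial_{v_1}\cdots\partial_{v_k}m_x)\big(h+t\,v_{k+1}/(N_{k+1}\sqrt\chi)\big)}{\chi^{(k-1)/2}N_1\cdots N_k}.$$
Then $|F|\le\phi$, and $|F^{(l)}|\le K_{k+l}$ by (2.4). Apply the Landau–Kolmogorov inequality
$$\|F'\|_\infty\le K\|F\|_\infty^{1-1/l}\|F^{(l)}\|_\infty^{1/l}$$
with $1-1/l\ge\theta$. ∎

## 3. Third and fourth cumulants

Assume (H1)–(H3). Fix $s$ and drop it from the notation, noting that $1\le\chi\le A\sqrt n$. Put
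$$a=\frac2p-1\in(0,1),\qquad\varepsilon=\chi^{-a/4}+\frac\chi{\sqrt n}\le K .$$
By (H2) and Hölder's inequality,
$$N(b)\le K\|b\|_\infty^a\|b\|^{1-a}+\frac\chi{\sqrt n}\|b\|\le K\|b\|.\tag{3.1}$$
In particular, each $m_x$ is $K$-Lipschitz in the Euclidean norm.

**Proposition 8.** *For every nonzero $v\in\mathbb R^V$ and every $\eta\in(0,1/2)$,*
$$\sup_h\|\partial_vC(h)\|_{\rm HS}\le K\varepsilon\chi^{3/2}\|v\|,\tag{3.2}$$
$$\sum_x\sup_h\|\nabla\partial_v^2m_x(h)\|\le K_\eta\,\varepsilon^{1/2}\chi^3\|v\|^2\,\min\Big(D^2\chi^{2A},\ \frac{n\|v\|_\infty^2}{\|v\|^2}\Big)^{\eta}.\tag{3.3}$$

*Proof.* **Step 1: bounded directions.** We first note that
$$|\partial_zC_{xy}|\le KG_{xy}.\tag{3.4}$$
When only $h_z$ varies, $C_{xy}$ is a polynomial of degree at most two in $t=\mu(\sigma_z=1)$. By (1.2), it takes values in $[0,G_{xy}]$ for all $t\in(0,1)$. Its derivative in $t$ is therefore $O(G_{xy})$. Since $\partial_zt=2t(1-t)$, this proves (3.4).

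Let $P=G/\chi$, which is symmetric and substochastic. Fix $x$ and $\theta\in[1/2,1)$. Take vectors with $\|b\|=1$ and $\|u\|_\infty,\|u'\|_\infty\le1$, and put $\phi=(P|u|)_x\le1$. We claim that, for all $h$,
$$|\partial_b\partial_um_x|\le K\phi^\theta\varepsilon\chi^{3/2},\qquad|\partial_{u'}\partial_b\partial_um_x|\le K\phi^{\theta^2}\varepsilon^{1/2}\chi^3.\tag{3.5}$$

Write $b=b'+b''$, where $b'$ contains the entries of modulus greater than $\chi^{-1/4}$. Then $\|b'\|_1\le\chi^{1/4}$, so (3.4) gives
$$|\partial_{b'}\partial_um_x|\le K\phi\chi^{5/4}\le K\phi^\theta\varepsilon\chi^{3/2}.$$
By (3.1), $N(b'')\le K\varepsilon$. Also $N(u)\le\chi$, and $|\partial_um_x|\le\phi\chi$ by (1.2). Lemma 7 with $k=1$ thus gives the same bound for $b''$. This proves the first inequality in (3.5).

The second follows from the first by Lemma 7, with $k=2$, directions $(u,b,u')$ and $(N_1,N_2,N_3)=(\chi,K,\chi)$.

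**Step 2: dyadic decomposition.** For $q\ge2$, let
$$\omega=\omega_q(x)=\Big(\sum_yP_{xy}|v_y|^q\Big)^{1/q}.$$
If $\omega=0$, then $\partial_vm_x\equiv0$ and $x$ contributes nothing. Otherwise, split $v$ according to the size of its entries:
$$v=\omega\sum_{k\ge0}2^ku_k,\qquad\|u_k\|_\infty\le1,$$
where for $k\ge1$ the vector $u_k$ is supported on $\{2^{k-1}\omega<|v_y|\le2^k\omega\}$. Markov's inequality gives $(P|u_k|)_x\le2^{-q(k-1)}$.

Take $q=2$ and $\theta=3/4$, and sum the first bound of (3.5) over $k$. This gives
$$\|\nabla\partial_vm_x\|\le K\varepsilon\chi^{3/2}\omega_2(x).$$
Since $\sum_x\omega_2(x)^2\le\|v\|^2$, we obtain (3.2).

Now take $q=2/(1-\eta)$, and choose $\theta$ with $q\theta^2>2$. Apply the second bound of (3.5) to each pair $u_k,u_l$, with the vector of larger index in the role of $u$. The series $\sum_{k,l}2^{k+l-q\theta^2\max(k,l)}$ converges, so
$$\sup_h\|\nabla\partial_v^2m_x\|\le K_\eta\,\varepsilon^{1/2}\chi^3\omega_q(x)^2 .$$

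It remains to sum over $x$, which we do in two ways. Subadditivity of $t\mapsto t^{1-\eta}$, Hölder's inequality and (H3) give
$$\sum_x\omega_q(x)^2\le\sum_yv_y^2\sum_xP_{xy}^{1-\eta}\le\sum_yv_y^2\Big(\sum_xP_{xy}^{1/2}\Big)^{2\eta}\le(D\chi^A)^{2\eta}\|v\|^2 .$$
Hölder's inequality in $x$ gives
$$\sum_x\omega_q(x)^2\le n^\eta\|v\|_q^2\le n^\eta\|v\|_\infty^{2\eta}\|v\|^{2-2\eta}.$$
Together these prove (3.3). ∎

## 4. Gaussian noise restores the mean-field amplitude

Put $Q=J+2I$, whose spectrum lies in $[1,3]$, and let $\|v\|_*^2=\langle v,Q^{-1}v\rangle$. Let $B$ be a Brownian motion in $\mathbb R^V$ with covariance $Q$. A subscript $s$ on $m$, $C$ or $\varepsilon$ refers to inverse temperature $T-s$.

Define
$$\Phi_s(h)=\log\sum_\sigma e^{\frac{T-s}2\langle\sigma,Q\sigma\rangle+\langle h,\sigma\rangle},\qquad\mathcal L=\partial_s+\tfrac12\sum_{x,y}Q_{xy}\partial_x\partial_y .$$
The diagonal of $Q$ does not affect the measure, so $\nabla\Phi_s=m_s$ and $\nabla^2\Phi_s=C_s$. From $\mathcal Le^\Phi=0$ we obtain
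$$\mathcal L\Phi=-\tfrac12\langle m,Qm\rangle,\qquad\mathcal Lm=-CQm,\tag{4.1}$$
$$\mathcal L\langle v,Cv\rangle=-\langle Cv,QCv\rangle-\langle Qm,\partial_v^2m\rangle.\tag{4.2}$$

Fix $0<\eta\le a/(32A)$, and define
$$e_s=D^\eta s^{a/32}+(\delta/s)^{1/8}.$$
We have $\varepsilon_s\le K\big(s^{a/4}+(s\sqrt n)^{-1}\big)$ and $s\sqrt n\ge s/\delta\ge1$. Hence
$$\varepsilon_s\le Ke_s,\qquad\varepsilon_s^{1/2}\min(D^2s^{-2A},ns^2)^\eta\le Ke_s^2.\tag{4.3}$$
For the second inequality, pair the term $s^{a/8}$ with the first entry of the minimum, and the term $(s\sqrt n)^{-1/2}$ with the second.

We will also use that, if $\kappa=s/r$ and $u\in[r,s]$, then $\chi_u\le\kappa\chi_s$ and $\varepsilon_u\le\kappa\varepsilon_s$.

**Proposition 9.** *Let $\delta\le r<s\le T$, $\kappa=s/r$ and $g\in\mathbb R^V$. Then, as quadratic forms,*
$$\mathbb E\,C_s(g+B_{s-r})\preceq\Big(\frac1{s-r}+\frac{K\kappa^2e_s}s\Big)Q^{-1}.$$

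*Proof.* Call the left side $\bar C$. Let $v$ maximize $\langle v,\bar Cv\rangle$ subject to $\|v\|_*=1$, and let $\lambda_*$ be the maximum. We may assume $\lambda_*\ge1/s$. Since $\lambda_*v=Q\bar Cv$, inequalities (1.2) and (3.1) give $\|v\|_\infty\le Ks$. Then (3.3) and (4.3) imply, for $u\in[r,s]$,
$$\sum_x\sup_h\|\nabla\partial_v^2m_{u,x}(h)\|\le K\kappa^4e_s^2s^{-3}.\tag{4.4}$$

Solve the ordinary differential equation
$$\dot g_u=Q\,\mathbb E\,m_u(g_u+B_{u-r}),\qquad g_s=g,$$
backwards on $[r,s]$. Its right side is bounded and Lipschitz in $g_u$. Put
$$\psi(u)=\mathbb E\langle v,C_u(g_u+B_{u-r})v\rangle,$$
so that $\psi(s)=\lambda_*$. By (4.2), with all functions evaluated at $g_u+B_{u-r}$,
$$\psi'(u)=-\mathbb E\langle C_uv,QC_uv\rangle-\sum_x\operatorname{Cov}\big((Qm_u)_x,\ \partial_v^2m_{u,x}\big).$$

By Cauchy–Schwarz and Jensen, the first term is at most $-\psi^2$. By the Gaussian Poincaré inequality, each covariance has modulus at most $3s$ times the product of the two Lipschitz constants. The function $(Qm_u)_x$ is $K$-Lipschitz. Thus (4.4) gives
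$$\psi'\le-\psi^2+\mathcal R^2,\qquad\mathcal R=K\kappa^2e_s/s .$$
The function $(u-r)^{-1}+\mathcal R$ is a supersolution that tends to infinity as $u\downarrow r$. Therefore $\psi(s)\le(s-r)^{-1}+\mathcal R$. ∎

**Proposition 10.** *Let $\ell:[\delta,T]\to\mathbb R^V$ be any deterministic continuous path, and put $h_s=\ell_s+B_{s-\delta}$. Let $X$ solve*
$$\dot X_s=QC_s(h_s)X_s\tag{4.5}$$
*with deterministic $X_\delta$. Then, for every $\alpha>0$,*
$$\mathbb E\|X_T\|^2\le K(A,p,\alpha)\,D^\alpha\delta^{-2}\|X_\delta\|^2 .$$

*Proof.* Assume $X_\delta\neq0$. By (1.2) and (H1),
$$0\le\frac d{ds}\|X_s\|_*^2=2\langle X_s,C_sX_s\rangle\le\frac{6A}s\|X_s\|_*^2.\tag{4.6}$$
Thus $\|X_s\|_*$ is nondecreasing. Moreover, the solution operator $R_{u,s}$ of (4.5), from time $u$ to time $s$, has norm at most $K(s/u)^{3A}$.

Fix $s$ and $2\le\kappa\le s/\delta$, and put $r=s/\kappa$. Let $\mathbb E_r$ denote expectation conditional on $(h_u)_{u\le r}$, and let $\bar X=\mathbb E_rX_s$. We first show that $X_s$ is concentrated around $\bar X$.

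Write $B=Q^{1/2}W$, where $W$ is standard. Shifting $W$ infinitesimally by $b$ from time $w-\delta$ onward shifts $h_u$ by $Q^{1/2}b$ for $u\ge w$. Third derivatives of $\Phi$ are symmetric, so $(\partial_{b}C)X=(\partial_XC)b$. The Malliavin derivative of $X_s$ is therefore the matrix
$$\mathsf M_w=\int_w^sR_{u,s}\,Q\,(\partial_{X_u}C_u)(h_u)\,Q^{1/2}\,du .$$
For $w\in[r,s]$, estimates (3.2) and (4.3) give
$$\|\mathsf M_w\|_{\rm HS}\le K\kappa^{3A+5/2}e_s\,s^{-1/2}\|X_s\|_* .$$
The Gaussian Poincaré inequality on Wiener space now yields
$$\mathbb E_r\|X_s-\bar X\|^2\le\int_r^s\mathbb E_r\|\mathsf M_w\|_{\rm HS}^2\,dw\le K\kappa^{6A+5}e_s^2\,\mathbb E_r\|X_s\|_*^2.\tag{4.7}$$

Next, write
$$\mathbb E_r\langle X_s,C_sX_s\rangle=\langle\bar X,(\mathbb E_rC_s)\bar X\rangle+\mathbb E_r\langle X_s-\bar X,C_s(X_s+\bar X)\rangle .$$
Bound the first term by Proposition 9 and Jensen's inequality. Bound the second by Cauchy–Schwarz, (4.7) and $\|C_s\|_{\rm op}\le A/s$. For $y(s)=\mathbb E\|X_s\|_*^2$, this gives
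$$\frac{s\,y'(s)}{2y(s)}\le1+\frac2\kappa+K\kappa^{3A+3}e_s .$$

Put $\gamma=1/(3A+4)$ and choose $\kappa=e_s^{-\gamma}$. This is at most $s/\delta$, because $e_s\ge(\delta/s)^{1/8}$. If it is less than 2, then $e_s^\gamma>1/2$, and we use (4.6) instead. In both cases,
$$\frac{s\,y'(s)}{2y(s)}\le\min\big(3A,\ 1+Ke_s^\gamma\big).$$

Let $s_1=D^{-32\eta/a}$, so that $e_s=(s/s_1)^{a/32}+(\delta/s)^{1/8}$. The integral of $e_s^\gamma/s$ over $\{\delta\le s\le s_1\}$ is at most $K$. For $s>s_1$, use the bound $3A$. Since $T\le A$, we obtain
$$y(T)\le K\,(T/\delta)^2\,D^{192A\eta/a}\,y(\delta).$$
Finally, choose $\eta$ small enough that $192A\eta/a\le\alpha$. ∎

## 5. Proof of Theorem 4

Let $\mu=\mu_{\beta,g}$, and let $f>0$ satisfy $\mu(f)=1$. Under $\mathbb P^f$, sample $\sigma\sim f\mu$ independently of $B$, and observe
$$h_s=g+(s-\delta)Q\sigma+B_{s-\delta},\qquad\delta\le s\le T .$$
Let $(\mathcal F_s)$ be the filtration of this process. Put
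$$\mu_s=\mu_{T-s,h_s},\qquad\nu_s=\frac{f\mu_s}{\mu_s(f)},\qquad Y_s=\nu_s(\sigma)-\mu_s(\sigma).$$

By the Cameron–Martin formula and Bayes' rule, $\nu_s$ is the conditional law of $\sigma$ given $\mathcal F_s$. Also, $d\mathbb P^f/d\mathbb P^1=\mu_s(f)$ on $\mathcal F_s$. Under $\mathbb P^f$,
$$dh_s=Q\,\nu_s(\sigma)\,ds+d\hat B_s,$$
where $\hat B$ is an $(\mathcal F_s)$-Brownian motion with covariance $Q$.

The identities (4.1) also hold with $f(\sigma)$ inserted in the partition function. Itô's formula then shows that $\log\mu_s(f)$ has drift $\frac12\langle Y_s,QY_s\rangle$. Writing $H(\cdot\,|\,\cdot)$ for relative entropy, we get, for every $s$,
$$\operatorname{Ent}_\mu f=\frac12\int_\delta^s\mathbb E^f\langle Y_u,QY_u\rangle\,du+\mathbb E^fH(\nu_s|\mu_s).\tag{5.1}$$

**The endpoint.** The measure $\mu_T$ is a product measure. Every product measure $\pi$ on $\{\pm1\}^V$ satisfies
$$\operatorname{Ent}_\pi f\le\mathcal E_\pi(\sqrt f),\qquad\sum_x\operatorname{Cov}_\pi(f,\sigma_x)^2\le\pi(f)\,\mathcal E_\pi(\sqrt f).$$
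The first is the tensorized two-point log-Sobolev inequality. For the second, let $t=\pi(\sigma_x=1)$, and let $f_\pm$ be $f$ with $\sigma_x=\pm1$. Then $\operatorname{Cov}_\pi(f,\sigma_x)=2t(1-t)\pi(f_+-f_-)$. Apply Cauchy–Schwarz together with
$$4t^2(1-t)^2\big(\sqrt{f_+}+\sqrt{f_-}\big)^2\le tf_++(1-t)f_- .$$
Since $\mathbb E^1\mu_T=\mu$, changing measure to $\mathbb P^1$ gives
$$\mathbb E^fH(\nu_T|\mu_T)\le\mathcal E_\mu(\sqrt f),\qquad\mathbb E^f\|Y_T\|^2\le\mathcal E_\mu(\sqrt f).\tag{5.2}$$

**Earlier times.** The process $\nu_u(\sigma)$ is a $\mathbb P^f$-martingale. By (4.1), $m_u(h_u)$ has drift $C_uQY_u$. Hence $Y_u$ has drift $-C_uQY_u$.

Fix $s$, and solve (4.5) on $[s,T]$ with $X_s=Y_s$. The drifts in $\langle Y_u,X_u\rangle$ cancel, so it is a bounded martingale. Thus
$$\mathbb E^f\|Y_s\|^2=\mathbb E^f\langle Y_T,X_T\rangle .$$

Conditionally on $\sigma$ and $\mathcal F_s$, the process $(h_u)_{u\ge s}$ is a deterministic path plus a Brownian motion, and $X_s$ is deterministic. The hypotheses of Theorem 4 remain true with $(\beta,\delta)$ replaced by $(T-s,s)$. Proposition 10 therefore gives
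$$\mathbb E^f\|X_T\|^2\le KD^\alpha s^{-2}\,\mathbb E^f\|Y_s\|^2 .$$
By Cauchy–Schwarz and (5.2),
$$\mathbb E^f\|Y_s\|^2\le KD^\alpha s^{-2}\,\mathcal E_\mu(\sqrt f).\tag{5.3}$$
Inserting (5.2) and (5.3) into (5.1), with $s=T$, gives $\operatorname{Ent}_\mu f\le KD^\alpha\delta^{-1}\mathcal E_\mu(\sqrt f)$. ∎

## 6. Applications

From now on, $\chi(\beta)$ denotes the largest row sum of $G$ on the graph in question. Constants may depend on $d$, $\lambda$ and $\Delta$.

We use the following equilibrium results, valid for $d\ge5$.

* **(E1)** On $\mathbb Z^d$, $\chi(\beta)\asymp(\beta_c-\beta)^{-1}$ for $\beta<\beta_c$ [A].
* **(E2)** On $\mathbb Z^d$, $G_{xy}\le K(1+\operatorname{dist}(x,y))^{2-d}$ for $\beta\le\beta_c$. This is the infrared bound; see [DP].
* **(E3)** On $\mathbb Z^d$ at $\beta_c$, the magnetization in a uniform field $b\in(0,1]$ has order $b^{1/3}$ [AF].
* **(E4)** In a free box of side $L$ at $\beta_c$, $\operatorname{Var}S\ge cL^{d+2}$. This is due to [CJN], whose assumption on the critical two-point function was proved in [DP].
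* **(E5)** On the torus, for $\beta<\beta_c$, we have $\chi(\beta)\le K/(\beta_c-\beta)$ and
$$G_{xy}\le K(1+\operatorname{dist}(x,y))^{2-d}+\frac K{n(\beta_c-\beta)}.$$
Moreover, $\chi(\beta_c-K_1n^{-1/2})\ge c\sqrt n$ for some constant $K_1$ and all large $L$ [LPS].

Fix $p\in(d/(d-2),2)$, so that $(1+\|x\|)^{2-d}\in\ell^p(\mathbb Z^d)$. Such a $p$ exists exactly when $d>4$.

On tori and on subsets of $\mathbb Z^d$, (H1) implies (H3) with $D=K(d)$ whenever $A\ge d$. To see this, let $\chi$ bound the row sums of $G$. Around each $x$, some sphere $\Sigma$ of radius between 1 and $\lceil2\chi\rceil$ satisfies $\sum_{y\in\Sigma}G_{xy}\le1/2$. Simon's inequality [S] states that $G_{xz}\le\sum_{y\in\Sigma}G_{xy}G_{yz}$ when $\Sigma$ separates $x$ from $z$. Iterating it gives
$$G_{xz}\le2^{\,1-\operatorname{dist}(x,z)/\lceil2\chi\rceil},$$
and hence $\sum_zG_{xz}^{1/2}\le K\chi^d$.

### 6.1 Proof of Theorem 1(a) and (b)

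By the Griffiths inequality, $G$ on any $V\subset\mathbb Z^d$ is bounded by its infinite-volume value. Thus (E2) gives (H2).

For (a), take $\delta=\beta_c-\beta$. Then (E1) gives (H1), and Theorem 4 applies. The inequality passes to the infinite-volume measure for local functions, which form a core. Testing the spectral gap with the sum of the spins in a large box gives $t_{\rm rel}\ge c\chi(\beta)\ge c/(\beta_c-\beta)$.

For (b), take $\beta=\beta_c$ and $\delta=L^{-2}$. By (E1) and (E2), the row sums of $G_s$ are at most
$$K\min\big((s-\delta)^{-1},\delta^{-1}\big)\le2K/s .$$
Theorem 4 gives the upper bound. The lower bound follows from (E4) and (1.1). ∎

### 6.2 Equilibrium estimates inside the window

The upper bounds in (E5) degenerate at $\beta_c$, so we first extend them across the window. Let $M_L(\beta,b)$ be the magnetization per site on the torus of side $L\ge3$, in the uniform field $b$.

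**Lemma 11.** *If $\beta\le\beta_c+\lambda n^{-1/2}$, then $M_L(\beta,b)\le Kb^{1/3}$ for all $b\ge n^{-3/4}$, and $\chi(\beta)\le K\sqrt n$.*

*Proof.* **Step 1: passing to a cover increases the magnetization.** The induction here is modelled on [DSS]. Let $\varpi$ be the projection from the torus of side $kL$ to the torus of side $L$. Take a subset $U$ of the smaller torus and $h\in[0,\infty)^U$. Let $m_x$ be the magnetization of the model on $U$. Let $\tilde m_x$ be the magnetization at any lift of $x$, in the model on $\varpi^{-1}U$ with field $h\circ\varpi$. We show that $\tilde m\ge m$, by induction on $|U|$.

Let $m_x^y$ be the magnetization conditional on $\sigma_y=1$. Let $\tilde m_x^y$ be the magnetization in the cover, conditional on all lifts of $y$ being plus. The induction hypothesis for $U\setminus\{y\}$ gives $\tilde m^y_x\ge m^y_x$, the case $x=y$ being trivial. We have
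$$\partial_ym_x=(1+m_y)(m_x^y-m_x),\qquad\partial_y\tilde m_x\ge(1+\tilde m_y)(\tilde m_x^y-\tilde m_x).$$
The first formula is an identity for $\operatorname{Cov}(\sigma_x,\sigma_y)$. For the second, sum that identity over the lifts of $y$. By GHS, the increase caused by pinning all lifts is at most the sum of the increases caused by pinning each one.

Therefore $w=\tilde m-m$ satisfies
$$\partial_yw_x\ge(m_x^y-m_x)\,w_y-(1+\tilde m_y)\,w_x .$$
The off-diagonal coefficients are nonnegative by FKG, and $w=0$ at $h=0$. The comparison principle for cooperative systems, applied along the segment from $0$ to $h$, gives $w\ge0$.

Let $k\to\infty$. The Gibbs state is unique for $b>0$, so (E3) gives $M_L(\beta_c,b)\le Kb^{1/3}$ for all $b>0$. By monotonicity, the same holds for $\beta\le\beta_c$.

**Step 2: above $\beta_c$.** GHS gives $\partial_\beta M_L\le M_L\,\partial_bM_L$. Let $\beta=\beta_c+t$ and $M_0=M_L(\beta,b)$. For $0\le u\le t$, put
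$$F(u)=M_L(\beta-u,\,b+2uM_0).$$
Then $F'\ge(2M_0-F)\,\partial_bM_L$ and $F(0)=M_0$, so $F\ge M_0$. By Step 1, $M_0\le K(b+2tM_0)^{1/3}$. Hence $M_0\le K(b^{1/3}+t^{1/2})$, which proves the first claim.

**Step 3: susceptibility.** As in [P], use the field $b=n^{-3/4}$ as a probe:
$$1+\tfrac12b^2n\chi(\beta)\le\mu_{\beta,0}(e^{bS})\le e^{nbM_L(\beta,b)}\le K .$$
This gives $\chi(\beta)\le K\sqrt n$. ∎

**Lemma 12.** *Let $|V|=n$. Suppose that, for all $\beta'<\beta_c$,*
$$\chi(\beta')\le\frac K{\beta_c-\beta'},\qquad G_{xy}\le\Gamma_{xy}+\frac K{n(\beta_c-\beta')},$$
*where the rows of $\Gamma$ have $\ell^p$ norm at most $K$. Suppose also that $\chi(\beta_c+\lambda n^{-1/2})\le K\sqrt n$. Then (H1) and (H2) hold, with a uniform $A$, for every $\beta\le\beta_c+\lambda n^{-1/2}$ and $\delta=\max(\beta_c-\beta,n^{-1/2})$.*

*Proof.* Put $\beta'=T-s$ and $\beta_*=\beta_c-n^{-1/2}$. We have
$$s\le(\lambda+2)\max(\beta_c-\beta',n^{-1/2}).$$
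This gives (H1) for all $s$, and (H2) when $\beta'\le\beta_*$.

At $\beta_*$, the rows $G_x$ have bounded Euclidean norm. The Lebowitz inequality gives
$$\partial_\beta\|G_x\|\le\chi(\beta)\|G_x\|,\qquad\partial_\beta G_{xy}\le\|G_x\|\,\|G_y\| .$$
The interval $[\beta_*,\beta_c+\lambda n^{-1/2}]$ has length $O(n^{-1/2})$, and $\chi=O(\sqrt n)$ on it. So the row norms stay bounded there, and each entry of $G$ increases by $O(n^{-1/2})$. This gives (H2) in the remaining range. ∎

### 6.3 Proof of Theorem 2

By (E5) and Lemmas 11 and 12, Theorem 4 applies with bounded $D$. Thus $C_{\rm LS}\le K/\delta$.

The lower bound in (E5), monotonicity in $\beta$ and $\partial_\beta\chi\le\chi^2$ together give $\chi(\beta)\ge c/\delta$. By (1.1), $t_{\rm rel}\asymp C_{\rm LS}\asymp1/\delta$.

To obtain the mixing time without losing a factor $\log n$, we need faster decay when the entropy is large. We claim that, for every $\beta'\le\beta$, every $g\in\mathbb R^V$ and every probability measure $\nu$,
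$$\|\nu(\sigma)-\mu_{\beta',g}(\sigma)\|^2\le K\sqrt{n\,\big(1+H(\nu|\mu_{\beta',g})\big)}.\tag{6.1}$$

Let $b\ge n^{-3/4}$, $\|v\|=b\sqrt n$ and $M=M_L(\beta',b)$. By convexity, FKG and (1.2),
$$\log\mu_{\beta',g}\big(e^{\langle v,\sigma-m(g)\rangle}\big)\le\langle v,m(g+v)-m(g)\rangle\le2\langle|v|,m(|v|)\rangle .$$
By monotonicity and GHS,
$$m(|v|)\le m(b\mathbf 1+|v|)\le M\mathbf 1+C(b\mathbf 1)|v| .$$
The row sums of $C(b\mathbf 1)$ equal $\partial_bM$, which is at most $M/b$ by concavity. So the logarithm above is at most $4nbM\le Kn\,b^{4/3}$, by Lemma 11.

The entropy inequality, optimized over the direction of $v$, now gives
$$b\sqrt n\,\|\nu(\sigma)-m(g)\|\le H(\nu|\mu_{\beta',g})+Kn\,b^{4/3}.$$
Choosing $b=\big((1+H(\nu|\mu_{\beta',g}))/n\big)^{3/4}$ proves (6.1).

Now let $\mu=\mu_{\beta,0}$, and let $f$ be a density with $H=\operatorname{Ent}_\mu f\ge1$. Write $\mathcal E=\mathcal E_\mu(\sqrt f)$. By (5.1), $\mathbb E^fH(\nu_s|\mu_s)\le H$. So (6.1), Jensen's inequality and (5.3) give
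$$\mathbb E^f\|Y_s\|^2\le K\min\big(\sqrt{nH},\ \mathcal E/s^2\big).$$
Integrating this in (5.1) and using (5.2) yields $H\le K(nH)^{1/4}\mathcal E^{1/2}+\mathcal E$. Since $H\le Kn$ always holds, it follows that
$$\mathcal E\ge c\,H^{3/2}n^{-1/2}.$$
By (1.1), the relative entropy of the dynamics from any initial state therefore satisfies
$$H(t)\le\max(1,Kn/t^2).\tag{6.2}$$

In particular, $H(1/\delta)\le K\delta^2n$. After time $1/\delta$, the entropy decays exponentially at rate at least $c\delta$. Pinsker's inequality gives $t_{\rm mix}\le K\delta^{-1}\log(1+\delta^2n)$.

For reversible chains, $t_{\rm mix}\ge c\,t_{\rm rel}$, and cutoff requires $t_{\rm mix}/t_{\rm rel}\to\infty$. The statements about the window follow. ∎

### 6.4 Proof of Theorem 1(c)

Let $a_L(t)=\mathbb E_+\sigma_0(t)$ on the torus at $\beta_c$. For fixed $t$, it converges to the value on $\mathbb Z^d$ as $L\to\infty$, by finite speed of propagation. By (6.1) and (6.2),
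$$n\,a_L(t)^2\le K\sqrt{n(1+n/t^2)} .$$
Letting $L\to\infty$ gives the upper bound.

For the lower bound, start the zero-field dynamics from $\mu^b=\mu_{\beta_c,b\mathbf 1}$, and let $\nu$ be its law at time $t$. Compare it with the stationary dynamics in field $b$. Each update contributes at most $b^2/2$ to the relative entropy of the two path laws. Hence $H(\nu|\mu^b)\le ntb^2/2$. The entropy inequality gives
$$-\tfrac b2\,\nu(S)\le\tfrac12ntb^2+\log\mu^b(e^{-bS/2})\le\tfrac12ntb^2-\tfrac12nb\,M_L(\beta_c,b/2).$$
By monotonicity of the dynamics,
$$a_L(t)\ge\nu(S)/n\ge M_L(\beta_c,b/2)-tb .$$
Let $L\to\infty$, apply (E3), and take $b=c't^{-3/2}$ with $c'$ small. The right side is then at least $ct^{-1/2}$. ∎

### 6.5 Proof of Theorem 3

The lower bound is [PS, Corollary 1.3].

By Friedman's theorem [Fr], with high probability all nontrivial eigenvalues of the adjacency matrix $\mathsf A$ have modulus at most $\Delta-c$. We prove the upper bound for every graph with this property.

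Let $\mathsf A_k$ count non-backtracking walks of length $k$, and let $p_k$ be $\mathsf A_k$ normalized to be stochastic. Fisher's bound [Fi] states that $G_{xy}$ is at most the generating function of self-avoiding walks from $x$ to $y$, with edge weight $\tanh(\beta/\Delta)$. Therefore
$$G_{xy}\le\tfrac32\sum_{k\ge0}\big((\Delta-1)\tanh(\beta/\Delta)\big)^kp_k(x,y).$$

For $k\ge2$, we have $\mathsf A_{k+1}=\mathsf A\mathsf A_k-(\Delta-1)\mathsf A_{k-1}$. On the nontrivial eigenspaces, the characteristic roots of this recurrence have modulus at most $\Delta-1-c'$. Hence
$$\|p_k(x,\cdot)-1/n\|\le Ke^{-c''k}.$$
The $\ell^1$ norms of these vectors are at most 2, so their $\ell^{3/2}$ norms are summable in $k$.

This verifies the subcritical hypotheses of Lemma 12, with $p=3/2$. The remaining hypothesis, with $\lambda=0$, is the bound $\chi(\beta_c)\le17\sqrt n$ of [P, Theorem 1.1], valid on every graph of maximum degree $\Delta$. Condition (H3) holds trivially with $D=n$.

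Theorem 4 and (1.1) now give $t_{\rm mix}\le K_\alpha n^{1/2+\alpha}\log n$ for every $\alpha>0$. ∎
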